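\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\bC}{{\bf C}}
\newcommand{\bR}{{\bf R}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\hrho}{\hat{\rho}}
\newcommand{\trho}{\tilde{\rho}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\shalf}{{\textstyle \frac{1}{2}}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}

\title{An existence theorem for $G_{2}$-manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns the problem of finding a torsion-free $G_{2}$-structure whose $3$-form has a given restriction $\rho$ to the boundary of a $7$-manifold. Such a restriction is a closed $SL(3,\bC)$-structure, so by the work of Hitchin \cite{H1} it determines an almost-complex structure, a volume form and a second $3$-form $\trho$. Donaldson \cite{D1} showed that $d\trho$ has type $(2,2)$ and controls the mean curvature of the boundary. He called $\rho$ {\it strictly mean-convex} if $d\trho$ is positive, deduced a priori bounds for solutions with such boundary values, and suggested them as the setting for an existence theory. We show that strict mean-convexity does imply existence when another end of the manifold is left free, and we find the exact condition of which it is a special case.

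Let $M$ be a compact, connected, oriented $7$-manifold with boundary $N\sqcup N'$. We assume that $N'$ is non-empty and connected and that $\pi_{1}(N')\rightarrow\pi_{1}(M)$ is onto; $N$ may be disconnected. The basic examples are a product cobordism, and the complement of an open ball in any simply connected manifold with boundary $N$. As in \cite{D1}, an {\it enhancement} $\hrho$ of a form $\rho$ on $N$ is a closed extension of $\rho$ over $M$, taken modulo forms $d\alpha$ with $\alpha\vert_{N}=0$.

\begin{thm}\label{main}
Let $\rho$ be a smooth closed $SL(3,\bC)$-structure on $N$ which extends to a positive $3$-form on $M$, and let $\hrho$ be an enhancement. The following are equivalent.
\begin{enumerate}
\item There is a smooth torsion-free $G_{2}$-structure $\phi$ on $M$ with boundary value $\hrho$ on $N$.
\item There is a closed $4$-form $\psi$ on $M$ whose restriction to $N$ is a positive form of type $(2,2)$.
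\end{enumerate}
In particular both hold if $\rho$ is strictly mean-convex. If $\det(\psi\vert_{N})>1$ everywhere then $\phi$ can be chosen with $*\phi$ cohomologous to $\psi$.
\end{thm}

The space of positive $3$-forms has the homotopy type of $\bR{\bf P}^{7}$, so the extension hypothesis just says that the spin structure defined by $\rho$ extends over $M$. The inequality in the last sentence is sharp up to the case of equality, since every solution has $\det(*\phi\vert_{N})=1$.

It follows that on a simply connected manifold any topologically admissible, strictly mean-convex boundary value is attained exactly, outside an arbitrarily small disc. The disc cannot in general be dispensed with. We also give an example in which the second condition fails. This example answers two questions from \cite[Section 4.2]{D1}: there are closed $G_{2}$-structures on a product joining non-isomorphic integrable structures, and joining a mean-concave structure to a mean-convex one.

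The earlier results on prescribing $\rho$ that we know of are perturbative or local. Donaldson \cite{D2} proved that the boundary value problem is elliptic and solved it near certain known solutions; see \cite{DL} for the Calabi-Yau analogue. Hitchin's evolution equation \cite{H2} extends a real-analytic {\it half-flat} pair $(\rho,\omega)$ to a neighbourhood of $N$, and Bryant \cite{B2} showed that this can fail for smooth pairs. That construction takes the $2$-form $\omega$ as given, and finding it is a global problem on $N$. Invariant mean-convex half-flat pairs on nilmanifolds were studied by Fino and Salvatore \cite{FS}. It is asserted in \cite[Section 4.2]{D1} that every real-analytic $\rho$ is one end of a short torsion-free cobordism. Theorem \ref{main} supplies the hypothesis which is needed for a cobordism to exist, removes analyticity, and allows the cobordism to have topology.

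Section 2 contains the algebra that we use. In Section 3 we find $\omega$, by convex integration followed by an elliptic perturbation. In Section 4 we solve the equations to infinite order along the union of $N$ and a $5$-dimensional skeleton of $M$, and in Section 5 we deform this formal solution to a genuine one. Section 6 contains the applications and the example.

\section{Basics}
\subsection{Linear algebra}

For a positive $3$-form $\phi$ we write $g_{\phi}$ for the metric and $\Theta(\phi)=*_{\phi}\phi$. The structure is torsion-free when $\phi$ and $\Theta(\phi)$ are closed. We use the decompositions $\Lambda^{2}=\Lambda^{2}_{7}\oplus\Lambda^{2}_{14}$ and $\Lambda^{3}=\Lambda^{3}_{1}\oplus\Lambda^{3}_{7}\oplus\Lambda^{3}_{27}$, and the formula
\begin{equation}\label{dtheta}
D\Theta_{\phi}=*\left({\textstyle\frac{4}{3}}\pi_{1}+\pi_{7}-\pi_{27}\right);
\end{equation}
see \cite{B1}. The space $\Lambda^{2}_{7}$ consists of the contractions $i_{v}\phi$, which have rank $6$ for $v\neq 0$. The symbol $\vert_{V}$ always denotes the pull-back of a form to a subspace or submanifold $V$.

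Let $t$ be a linear function with $\vert dt\vert=1$ and let $V$ be its kernel. Then
\begin{equation}\label{split}
\phi=\omega\wedge dt+\rho,\qquad \Theta(\phi)\vert_{V}=\shalf\omega^{2},
\end{equation}
where $\rho$ is the real part of a complex volume form for a complex structure $I$ on $V$, and $\omega$ is a positive $(1,1)$-form with $\omega^{3}=6\,\vol_{\rho}$. Every such pair $(\rho,\omega)$ arises. The positive forms with a given restriction to $V$ make up a convex set \cite{D1}.

The volume form identifies real $(2,2)$-forms with Hermitian forms on $\Lambda^{1,0}$, so they have a determinant and a notion of positivity. The positive ones are the forms $\shalf\omega^{2}$ with $\omega$ a positive $(1,1)$-form, and
$$\det(\shalf\omega^{2})=\left(\omega^{3}/6\,\vol_{\rho}\right)^{2}.$$
These notions do not change if $I$ is replaced by $-I$. By (\ref{split}), the first condition in Theorem \ref{main} implies the second. If $\rho$ is strictly mean-convex then the second condition holds, with $\psi$ the exterior derivative of any extension of $\trho$. So our task is to construct $\phi$ from $\psi$.

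Let $\Lambda_{8}\subset\Lambda^{4}V^{*}$ be the space of $(2,2)$-forms whose product with $\omega$ vanishes. We need three facts about it.
\begin{itemize}
\item[(a)] A $4$-form $F$ satisfies $i_{v}\phi\wedge dt\wedge F=0$ for all $v$ if and only if $F\vert_{V}\in\Lambda_{8}$. Indeed the forms $(i_{v}\phi)\vert_{V}$ are the sums of multiples of $\omega$ and forms of type $(2,0)+(0,2)$, and these make up the annihilator of $\Lambda_{8}$.
\item[(b)] If $F\vert_{V}\in\Lambda_{8}$ then $F=D\Theta_{\phi}(dt\wedge\alpha)-dt\wedge\gamma$ for some $\alpha,\gamma$. To see this write $F\vert_{V}=\omega\wedge\alpha$ with $\alpha$ a primitive $(1,1)$-form, and differentiate (\ref{split}) as $\omega$ varies in the direction $\alpha$.
\item[(c)] For non-zero $\xi\in V^{*}$ the map $\gamma\mapsto\xi\wedge\gamma$ is onto $\Lambda^{4}V^{*}/\Lambda_{8}$. For if $v\neq 0$ then $(i_{v}\phi)\vert_{V}$ has rank at least $4$, so its product with $\xi$ is not zero.
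\end{itemize}

\subsection{The Bianchi identity}

For a $3$-form $\chi$ and a $4$-form $F$ on a $7$-manifold define a section $B(\chi,F)$ of $T^{*}\otimes\Lambda^{7}$ by
$$B(\chi,F)(v)=i_{v}\chi\wedge dF.$$
If $\phi$ is closed and positive and $v$ has compact support then
\begin{equation}\label{adjoint}
\int B(\phi,F)(v)=-\int {\cal L}_{v}\phi\wedge F.
\end{equation}
For $F=\Theta(\phi)$ the right hand side is a multiple of the variation of the volume under the flow of $v$, which is zero. Hence
\begin{equation}\label{bianchi}
B(\phi,\Theta(\phi))=0.
\end{equation}
We regard the torsion-free condition as the equation $\Theta(\phi)=\psi$ for a pair of closed forms. Its linearisation, for exact variations, is the operator
$$L(\alpha,\gamma)=D\Theta_{\phi}(d\alpha)-d\gamma .$$
Differentiating (\ref{bianchi}) gives
\begin{equation}\label{linbianchi}
B(\phi,L(\alpha,\gamma))+B(d\alpha,\Theta(\phi))=0.
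\end{equation}

\begin{lem}\label{poly}
Let $\phi$ be a constant positive form on $\bR^{7}$. Let $F$ be a $4$-form with $B(\phi,F)=0$, whose coefficients are homogeneous polynomials of degree $m$ in $k$ orthonormal linear co-ordinates. Suppose that $k\geq 2$, or that $k=1$ and $m\geq 1$. Then $F=L(\alpha,\gamma)$, where $\alpha,\gamma$ have coefficients which are homogeneous polynomials of degree $m+1$ in the same co-ordinates.
\end{lem}

By (\ref{linbianchi}) we may subtract such forms $L(\alpha,\gamma)$ without affecting the hypothesis. Let $t$ be one of the co-ordinates and suppose that $F=t^{j}F_{j}+O(t^{j+1})$, with the coefficients of $F_{j}$ independent of $t$. If $F_{j}\vert_{V}$ takes values in $\Lambda_{8}$ then by (b) we can remove this term, using forms $\alpha,\gamma$ divisible by $t^{j+1}$. For $j\geq 1$ the condition holds, by (a) and the coefficient of $t^{j-1}$ in $B(\phi,F)$. It remains to arrange it for $j=0$ when there is a second co-ordinate $u$. If the class of $F_{0}\vert_{V}$ modulo $\Lambda_{8}$ is divisible by $u^{i}$, then by (c) we can make it divisible by $u^{i+1}$ by subtracting a form $d(u^{i+1}\gamma)$. After at most $m+1$ steps this class vanishes, and the lemma follows.

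\section{Balanced metrics with given volume form}

In this section $N$ is a compact $6$-manifold with an $SL(3,\bC)$-structure, and ${\cal Z}$ is the space of smooth exact real $4$-forms of type $(2,2)$.

\begin{prop}\label{balanced}
Let $\sigma_{0}$ be a smooth closed positive $(2,2)$-form with $\det\sigma_{0}>1$ everywhere. Then there is a positive form $\sigma=\shalf\omega^{2}$ in $\sigma_{0}+{\cal Z}$ such that $\det\sigma=1$ and the map $z\mapsto\omega\wedge z$ takes ${\cal Z}$ onto $\Omega^{6}(N)$.
\end{prop}

In the integrable case this is a de Rham version of the form-type Calabi-Yau equation of Fu, Wang and Wu \cite{FWW}; see also \cite{STW}. The oscillations below are related to the solutions on tori found in \cite{FWW}. The iteration follows the pattern of Nash \cite{N}, and of its quantitative form in \cite{CDS}.

Write $\ell(\sigma)=\log\det\sigma$. The derivative of $\ell$ at $\sigma=\shalf\omega^{2}$ is $\ell'_{\sigma}(z)=6\,\omega\wedge z/\omega^{3}$.

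\subsection{Oscillations}

Fix a Hermitian metric, with $(1,1)$-form $\omega_{0}$, and let $D$ be the restriction of $d$ to real $(2,2)$-forms. A non-zero decomposable real $2$-form has a non-zero $(1,1)$ part. By duality the complex $\Omega^{2,2}\rightarrow\Omega^{5}\rightarrow\Omega^{6}$ is elliptic at the middle term. If $G$ is the Green's operator of $DD^{*}+d^{*}d$ then $F-D^{*}G\,dF$ is closed for every $(2,2)$-form $F$. Its cohomology class is computed by pairing $F$ with finitely many smooth forms. Subtracting a representative of this class, from a fixed finite-dimensional space of closed $(2,2)$-forms, we get a linear map $\Pi:\Omega^{2,2}\rightarrow{\cal Z}$ with
\begin{equation}\label{proj}
\Vert F-\Pi F\Vert_{W^{k,q}}\leq C\left(\Vert dF\Vert_{W^{k-1,q}}+\Vert F\Vert_{W^{-1,q}}\right)
\end{equation}
for $k\geq0$ and $1<q<\infty$. There are corresponding estimates in H\"older spaces. Until the end of 3.2 a norm without subscript is that of $W^{1,12}$.

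Cover $N$ by co-ordinate charts $U_{1},\dots,U_{J}$ and choose smooth functions $\chi_{j}\geq0$, compactly supported in $U_{j}$, with $\sum\chi_{j}^{2}=1$. On $U_{j}$ fix a co-ordinate function $h$ and a frame for $\Lambda^{1,0}$ beginning with $(dh)^{1,0}$. Given a positive form $\sigma$, the Gram-Schmidt process produces a frame in which $\sigma$ is the identity matrix. For a smooth function $0\leq a<1$ supported in the support of $\chi_{j}$, and a number $\lambda\geq1$, let $F$ be the $(2,2)$-form with matrix
$$\begin{pmatrix}0&0&0\\0&0&ae^{i\lambda h}\\0&ae^{-i\lambda h}&0\end{pmatrix}$$
in this frame. Then $(1-a)\sigma\leq\sigma+F\leq(1+a)\sigma$ and
\begin{equation}\label{det}
\ell(\sigma+F)=\ell(\sigma)+\log(1-a^{2}),\qquad \ell'_{\sigma+F}(F)=-\frac{2a^{2}}{1-a^{2}}.
\end{equation}

We can write $F={\rm Re}(e^{i\lambda h}A)$, where $A$ is the product of $a$ with a smooth fibrewise function of $\sigma$. Since the first row and column vanish, $dh\wedge A=0$. Hence $\Vert dF\Vert_{L^{12}}\leq C\Vert A\Vert$. Also, if $Y$ is a vector field with $dh(Y)=1$,
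$$i\lambda e^{i\lambda h}A=d\left(e^{i\lambda h}i_{Y}A\right)-e^{i\lambda h}\,d(i_{Y}A),$$
so the $W^{-1,12}$ norms of $F$ and $dF$ are at most $C\lambda^{-1}\Vert A\Vert$. Apply (\ref{proj}) with $k=0,1$, together with the inequality $\Vert f\Vert_{C^{0}}^{2}\leq C\Vert f\Vert\,\Vert f\Vert_{L^{12}}$ in dimension $6$. We obtain
\begin{equation}\label{osc}
\Vert F-\Pi F\Vert_{C^{0}}\leq C\lambda^{-1/2}\Vert A\Vert,\qquad \Vert\Pi F\Vert\leq C\lambda\Vert A\Vert .
\end{equation}

\subsection{The iteration}

Suppose that $\delta$ is a constant with $r=\ell(\sigma)-\delta>0$ everywhere. The functions
$$a_{j}=\left(1-\exp(-\chi_{j}^{2}r)\right)^{1/2}$$
are smooth, being $\chi_{j}\sqrt{r}$ times a smooth function of $\chi_{j}^{2}r$. A {\it stage} consists of $J$ steps, one for each chart in some order. In each step we add $\Pi F$ to the current form, where $F$ is built from the current form with amplitude $a_{j}$. By (\ref{det}) the result has $\ell=\delta$, up to the errors $F-\Pi F$.

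Apply one stage to $\sigma_{0}$, with a small constant $\delta_{1}>0$, choosing the frequencies large in turn. We get $\sigma_{1}$ with $\vert\ell(\sigma_{1})-\delta_{1}\vert\leq\delta_{1}^{2}$. The amplitudes are bounded away from $1$, so we can suppose that $\sigma_{1}$ takes values in a compact set of positive forms which is independent of $\delta_{1}$. The constants below depend only on a fixed compact neighbourhood of this set, and we take $\delta_{1}$ small compared with them.

Put $b=13^{J}$ and $\delta_{n+1}=\delta_{n}^{b}$, and choose $p\geq b$ so that $\Vert\sigma_{1}\Vert\leq\delta_{1}^{-p}$. We construct $\sigma_{n}\in\sigma_{0}+{\cal Z}$ with
\begin{equation}\label{induct}
\vert\ell(\sigma_{n})-\delta_{n}\vert\leq\delta_{n}^{2},\qquad \Vert\sigma_{n}\Vert\leq\delta_{n}^{-p},\qquad \Vert\sigma_{n+1}-\sigma_{n}\Vert_{C^{0}}\leq C\delta_{n}^{1/2}.
\end{equation}
To obtain $\sigma_{n+1}$ apply a stage to $\sigma_{n}$ with $\delta=\delta_{n+1}$. Here $r=\delta_{n}+O(\delta_{n}^{2})$, so $a_{j}\leq C\delta_{n}^{1/2}$ and $\Vert a_{j}\Vert\leq C\delta_{n}^{-p-1/2}$. Suppose that before one of the steps the current form has norm at most $\mu$, where $\mu\geq\delta_{n}^{-p}$. Then $\Vert A\Vert\leq\mu^{2}$, and we take $\lambda=\mu^{10}$. By (\ref{osc}) the error is at most $C\mu^{-3}\leq C\delta_{n+1}^{3}$ and the new form has norm at most $\mu^{13}$. After $J$ steps the norm is at most $\delta_{n}^{-pb}=\delta_{n+1}^{-p}$. This proves (\ref{induct}), and the last inequality there keeps all the forms in the chosen neighbourhood. We vary the order of the steps so that each chart comes last infinitely often.

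Since $W^{1,12}\subset C^{0,1/2}$, interpolation in (\ref{induct}) shows that $\sigma_{n}$ converges in $C^{0,\theta}$ for some $\theta>0$. The limit $\sigma_{\infty}$ is positive and $\ell(\sigma_{\infty})=0$.

\begin{lem}\label{dense}
The space $\ell'_{\sigma_{\infty}}({\cal Z})$ is dense in $C^{0}(N)$.
\end{lem}

Let $F$ be the last oscillation in the stage leading from $\sigma_{n}$ to $\sigma_{n+1}$, and let $U_{j}$ be its chart. If $\sigma$ is the form from which $F$ was built then $\sigma_{\infty}=\sigma+F+O(\delta_{n+1}^{1/2})$. For a fixed smooth function $g$ the estimate (\ref{osc}) applies equally to $gF$. So (\ref{det}) gives
$$\ell'_{\sigma_{\infty}}(\Pi(gF))=-\frac{2g\,a_{j}^{2}}{1-a_{j}^{2}}+O(\delta_{n+1}^{1/2})=-2\delta_{n}\,g\chi_{j}^{2}+O(\delta_{n}^{2}).$$
Divide by $\delta_{n}$ and let $n\rightarrow\infty$ with $j$ fixed. We see that $g\chi_{j}^{2}$ lies in the closure of the image. Summing over $j$, so does $g$.

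\subsection{Smoothing}

For a function $f$ define
$$Pf=\Pi\left((dIdf)^{1,1}\wedge\omega_{0}\right)=(dIdf)^{1,1}\wedge\omega_{0}+Rf.$$
The part of $dIdf$ of type $(2,0)+(0,2)$ involves only one derivative of $f$. Therefore the exterior derivative of $(dIdf)^{1,1}\wedge\omega_{0}$ involves only two, and by (\ref{proj}) the remainder $R$ is an operator of order $1$. The form $\xi\wedge I\xi\wedge\omega_{0}$ is semi-definite and non-zero for $\xi\neq0$. So for any positive $\sigma$ the leading part of $\ell'_{\sigma}P$ is a scalar elliptic operator of second order.

Choose $q$ with $W^{1,q}\subset C^{0,\theta}$. The operator $\ell'_{\sigma_{\infty}}P:W^{2,q}\rightarrow L^{q}$ is Fredholm. By Lemma \ref{dense} there is a finite-dimensional subspace ${\cal Z}_{0}\subset{\cal Z}$ such that
$$(f,z)\mapsto\ell'_{\sigma_{\infty}}(Pf+z)$$
maps $W^{2,q}\oplus{\cal Z}_{0}$ onto $L^{q}$. Since $Rf\in C^{0,\theta}$ for $f\in W^{2,q}$, Schauder theory shows that it also maps $C^{2,\theta}\oplus{\cal Z}_{0}$ onto $C^{0,\theta}$. By the implicit function theorem, for large $n$ there is a small solution $(f,z)\in C^{2,\theta}\oplus{\cal Z}_{0}$ of
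$$\ell(\sigma_{n}+Pf+z)=0,$$
at which the linearisation is still onto. Now $\sigma_{n}$ and $z$ are smooth. If $f\in C^{k,\theta}$ with $k\geq 2$ then $Rf\in C^{k-1,\theta}$, and elliptic regularity gives $f\in C^{k+1,\theta}$. So $f$ is smooth. In the same way the linearised equation has a smooth solution for every smooth right hand side. The form $\sigma=\sigma_{n}+Pf+z$ has the properties stated in Proposition \ref{balanced}.

\section{Formal solutions}

We now assume the second condition of Theorem \ref{main}. Multiplying $\psi$ by a constant if necessary, we have $\det(\psi\vert_{N})>1$. After adding an exact form to $\psi$ we can suppose that $\psi\vert_{N}$ is the form $\sigma=\shalf\omega^{2}$ of Proposition \ref{balanced}.

Attach a collar to $M$ along $N'$, to get a manifold $M^{+}$, and choose a smooth triangulation of $M^{+}$ in which $M$ is a subcomplex. Let $K$ be the union of $N$ and the simplices of $M$ of dimension at most $5$. A smooth form is {\it flat} along a set if it vanishes to infinite order there.

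Let ${\cal H}$ be the space of closed $2$-forms on $N$ of type $(2,0)+(0,2)$. By (c), the operator taking a $3$-form $\gamma$ on $N$ to the part of $d\gamma$ of type $(3,1)+(1,3)$ has surjective symbol. So ${\cal H}$ is finite-dimensional and the image of this operator is the annihilator of ${\cal H}$. We shall consider $4$-forms $F$ such that
\begin{equation}\label{moment}
\int_{N}F\wedge\kappa=0\quad\mbox{for all }\kappa\in{\cal H}.
\end{equation}

\begin{prop}\label{formal}
There are closed forms $\phi,\psi$ on $M^{+}$, representing $\hrho$ and the given class in $H^{4}(M)$, with the following properties.
\begin{enumerate}
\item The form $\phi$ is positive near $K$, we have $\psi\vert_{N}=\sigma$, and $E_{0}=\Theta(\phi)-\psi$ is flat along $K$.
\item If a smooth $4$-form $F$, defined near $K$, satisfies $B(\phi,F)=0$ and {\rm (\ref{moment})}, then there are smooth forms $\alpha,\gamma$ on $M^{+}$ with $\alpha\vert_{N}=0$ such that $F-L(\alpha,\gamma)$ is flat along $K$.
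\end{enumerate}
\end{prop}

\subsection{An approximate solution}

Start with any closed representatives $\phi,\psi$ with $\psi\vert_{N}=\sigma$, and let $t$ be a collar co-ordinate at $N$. Adding forms $d(t\alpha)$ and $d(t\gamma)$ we arrange that $\phi=\omega\wedge dt+\rho$ and $\psi=\Theta(\phi)$ at the points of $N$. Here the signs of $I$ and $\omega$ are chosen to make $\phi$ positive. By the convexity noted in 2.1, the given positive extension of $\rho$ can be modified to agree with $\phi$ near $N$. So for any $\epsilon>0$ there are forms $\phi',\psi'$ on $M^{+}$, not necessarily closed, which agree with $\phi,\psi$ near $N$, with $\phi'$ positive and $\vert\Theta(\phi')-\psi'\vert<\epsilon$. The norm is that defined by $\phi'$.

We use the holonomic approximation theorem of Eliashberg and Mishachev \cite[Section 3.1]{EM}; see \cite{CN} for related applications to $G_{2}$-structures. It states that a section of a jet bundle can be uniformly approximated by the jet of a section, on a neighbourhood of a slightly isotoped copy of any polyhedron of positive codimension. Nothing need be changed near a subpolyhedron where the section is already holonomic. The pair $(\phi'-\phi,\psi'-\psi)$ is the formal exterior derivative of a section of the bundle of $1$-jets of pairs $(\alpha,\gamma)$, vanishing near $N$. Apply the theorem to this section and the pair $(K,N)$, and pull back by the isotopy. We obtain new closed representatives $\phi,\psi$, unchanged near $N$, such that near $K$ the form $\phi$ is positive and
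$$E=\Theta(\phi)-\psi$$
has norm less than $\epsilon$.

\subsection{Taylor series}

We make $E$ flat along $N$, and then along the remaining simplices of $K$ in order of dimension. Let $\Delta$ be $N$ or one of these simplices. Choose normal co-ordinates $\nu$ which are orthonormal along $\Delta$. There is one such co-ordinate in the first case and at least two in the second. Inductively, $E$ is flat along $\partial\Delta$.

We first make $E$ vanish on $\Delta$. For $\Delta=N$ it already does. At a point of a simplex consider the algebraic equation
$$\Theta(\phi+\chi)=\psi+\chi',\qquad \chi\vert_{T\Delta}=0,\quad \chi'\vert_{T\Delta}=0.$$
Its linearisation is onto, by the case $m=0$ of Lemma \ref{poly}. The possible tangent spaces form a compact set. So, if $\vert E\vert$ is less than an absolute constant, there is a unique small solution orthogonal to the kernel of the linearisation. It is smooth on $\Delta$, flat along $\partial\Delta$, and bounded by an absolute multiple of $\vert E\vert$. Along $\Delta$ we can write it as $(d\alpha,d\gamma)$, with $\alpha,\gamma$ linear in $\nu$.

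Next suppose that $E=O(\vert\nu\vert^{m})$ with $m\geq1$. By (\ref{bianchi}) we have $B(\phi,E)=0$. The terms of degree $m-1$ in this identity say that, at each point of $\Delta$, the leading term of $E$ satisfies the hypothesis of Lemma \ref{poly}. So we can remove that term by adding $(d\alpha,d\gamma)$, with $\alpha,\gamma$ homogeneous of degree $m+1$ in $\nu$. Tangential derivatives and non-linear terms contribute only at higher order. Lemma \ref{poly} asserts the exactness of a sequence of bundle maps over $\Delta$, so these maps have constant rank, and $(\alpha,\gamma)$ can be obtained from the leading term by a smooth bundle map. In particular their coefficients are flat along $\partial\Delta$. By Borel's lemma there are smooth forms $\alpha,\gamma$ having the Taylor series constructed in this way.

Finally we cut these forms off. Let $w$ be the product of the barycentric co-ordinates on $\Delta$, with $w=1$ if $\Delta=N$. Multiply by $\zeta(\vert\nu\vert/\tau w)$, where $\zeta$ is a fixed cut-off function equal to $1$ near $0$ and $\tau$ is small. The derivatives of this factor grow at most like negative powers of the distance to $\partial\Delta$, so the products are smooth and flat along $\partial\Delta$. For small $\tau$ their support meets the part of $K$ already treated only in $\partial\Delta$. The supports belonging to different simplices of one dimension meet only in the lower skeleton. The resulting change in $(\phi,\psi)$ is bounded by $C\sup_{\Delta}\vert E\vert+o(1)$ as $\tau\rightarrow0$, where $C$ is an absolute constant. There are only six dimensions to treat, so if $\epsilon$ is small enough the required smallness of $E$ persists. This proves the first part of Proposition \ref{formal}.

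The second part is the linear version of the same argument. By (\ref{linbianchi}), for any $\alpha,\gamma$ the section
$$B(\phi,F-L(\alpha,\gamma))=B(d\alpha,E_{0})$$
is flat along $K$. So Lemma \ref{poly} applies at every step, except for the term of order $0$ along $N$. There, (\ref{moment}) allows us to add an exact form to $F$ so that $F\vert_{N}$ has type $(2,2)$. The last assertion of Proposition \ref{balanced} allows us to add another so that $F\vert_{N}$ lies in $\Lambda_{8}$. Then (b) removes the term of order $0$, using forms $\alpha,\gamma$ divisible by $t$.

\section{Genuine solutions}

Fix $\phi,\psi$ as in Proposition \ref{formal}. Choose a compact neighbourhood $X$ of $K$ with smooth boundary, and a compact neighbourhood $X^{+}$ of $X$. We take them so small that $\phi$ is positive on $X^{+}$ and that $X^{+}$ misses the barycentres of the $7$-simplices and the far end of the collar. Extend $g_{\phi}$ from $X^{+}$ to a metric on $M^{+}$. Fix an integer $s\geq8$ and let ${\cal A}$ be the space of $2$-forms $\alpha$ on $X$ of Sobolev class $H^{s+1}$ with $\alpha\vert_{N}=0$. When necessary we extend tensors from $X$ to $X^{+}$ by fixed bounded extension operators.

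We want to replace the error $E_{0}$ by a nearby form which vanishes near $K$. The difficulty is that the new error must satisfy the Bianchi identity for the new $3$-form.

\subsection{Moving sources away from $K$}

Solution operators with controlled support play a similar part in the study of the Einstein constraints, as in \cite{C} and \cite{MT}. We use Bogovskii's theorem \cite{Bo}, \cite{CM}. Write $H^{k}_{0}(U)$ for the $H^{k}$ sections supported in a closed Euclidean ball $U$. The theorem says that a function in $H^{k}_{0}(U)$ with integral zero is the divergence of a vector field in $H^{k+1}_{0}(U)$.

Fix a small constant $c$. Take a Whitney cover of $X\setminus K$ by balls $U_{j}$ of bounded overlap, with centres $x_{j}$ and radii $r_{j}=c\,{\rm dist}(x_{j},K)$. Take a subordinate partition of unity with $\vert\nabla^{k}\zeta_{j}\vert\leq C_{k}r_{j}^{-k}$. For an integer $m>s$ let ${\cal W}$ be the Banach space of $H^{s-1}$ sections $f$ of $T^{*}\otimes\Lambda^{7}$ over $X$ for which
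$$\Vert f\Vert_{H^{s-1}}+\sup_{j}\,r_{j}^{s-m}\Vert\zeta_{j}f\Vert_{H^{s-1}}<\infty .$$
Let ${\cal E}$ be the closure in $C^{m}(X)$ of the smooth $4$-forms which vanish near $K$. It contains all smooth forms which are flat along $K$. By Taylor's theorem, $B$ is a bounded bilinear map
\begin{equation}\label{bilinear}
B:H^{s-1}\times{\cal E}\rightarrow{\cal W}.
\end{equation}

\begin{lem}\label{source}
If $m$ is large then, for $\alpha$ near $0$ in ${\cal A}$, there are bounded linear maps $S_{\alpha}$ from ${\cal W}$ to the $H^{s}$ $4$-forms on $X$, continuously differentiable in $\alpha$, such that
$$B(\phi+d\alpha,S_{\alpha}f)=f.$$
The form $S_{\alpha}f$ vanishes on $N$, and it vanishes near $K$ if $f$ does.
\end{lem}

First let $U$ be the unit ball in $\bR^{7}$, with the standard constant positive form $\phi_{0}$. The form ${\cal L}_{v}\phi_{0}$ determines $h={\cal L}_{v}g_{\phi_{0}}$ algebraically, and
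$$2\partial_{i}\partial_{j}v_{k}=\partial_{i}h_{jk}+\partial_{j}h_{ik}-\partial_{k}h_{ij}.$$
Take adjoints and use (\ref{adjoint}). It follows that any section $\sum\partial_{i}\partial_{j}G^{ij}$ with $G^{ij}\in H^{s+1}_{0}(U)$ equals $B(\phi_{0},F)$ for some $F\in H^{s}_{0}(U)$. By two applications of Bogovskii's theorem, every $f\in H^{s-1}_{0}(U)$ whose moments of orders $0$ and $1$ vanish is of this kind. The moments can be corrected by a section supported in $\shalf U$. Hence
$$(F,f')\mapsto B(\chi,F)+f',\qquad H^{s}_{0}(U)\oplus H^{s-1}_{0}(\shalf U)\rightarrow H^{s-1}_{0}(U),$$
is onto for $\chi=\phi_{0}$. It therefore has a right inverse depending smoothly on $\chi$, for $\chi$ near $\phi_{0}$ in $H^{s-1}(U)$.

After rescaling, this applies with uniform bounds to $\chi=\phi+d\alpha$ on all small balls in $X^{+}$. Indeed the derivatives of $d\alpha$ of order at most $3$ are uniformly small, and those of order $k\geq4$ have their $L^{2}$ norms multiplied by $r^{k-7/2}\leq 1$ on rescaling a ball of radius $r$.

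Join $x_{j}$ by a straight segment to the barycentre of a $7$-simplex containing it. After arc length $l$ the distance to $K$ is at least ${\rm dist}(x_{j},K)-l$. It is also at least a fixed multiple of $l$, since this is true of the distance to the boundary of the simplex. So it is at least a fixed multiple of $r_{j}+l$. Starting with $U_{j}$, place balls along the segment, each with radius $c$ times the distance from its centre to $K$, advancing each time by a tenth of the radius. Each ball contains the concentric half of its predecessor. After $O(\vert\log r_{j}\vert)$ steps we reach a ball disjoint from $X$, and if $c$ is small all the balls lie in $X^{+}$.

Apply the local right inverse to $\zeta_{j}f$, then to the remainder $f'$ in the next ball, and so on. The sum of the forms produced is a $4$-form $F_{j}$ which vanishes near $K$ and satisfies $B(\phi+d\alpha,F_{j})=\zeta_{j}f$ on $X$. Each step multiplies the rescaled norms by a bounded factor, so
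$$\Vert F_{j}\Vert_{H^{s}}\leq Cr_{j}^{-C}\Vert\zeta_{j}f\Vert_{H^{s-1}},$$
with $C$ independent of $j$ and $m$. Bounds of the same form hold for the first two derivatives with respect to $\alpha$. Since $\sum r_{j}^{7}<\infty$, for large $m$ the sum $S_{\alpha}f=\sum F_{j}$ converges and has the stated properties.

\subsection{The linear problem}

We use the following result of Donaldson \cite{D2}. For sections $\beta$ of $\Lambda^{2}_{14}$, the Laplace equation with the boundary conditions
\begin{equation}\label{bc}
(\beta\vert_{\partial X})^{1,1}=0,\qquad (d^{*}\beta)\vert_{\partial X}=0
\end{equation}
is an elliptic boundary value problem. (The $(1,1)$ part of $\beta\vert_{\partial X}$ is automatically primitive, so there are $8+6$ conditions.) This is stated in \cite{D2} for torsion-free structures. Ellipticity depends only on the leading symbols, so it holds for the operator $\pi_{14}\Delta$ defined by our $\phi$, where $\Delta$ now denotes the Hodge Laplacian. The next lemma adapts the argument of \cite{D2} to allow for torsion.

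\begin{lem}\label{parametrix}
There is a bounded linear map $Q$, taking an $H^{s}$ $4$-form $F$ with $B(\phi,F)=0$ to a pair $(\alpha,\gamma)\in{\cal A}\times H^{s+1}$, such that $F\mapsto LQF-F$ is bounded into $H^{s+1}$.
\end{lem}

The hypothesis says that $*dF$ is a section of $\Lambda^{2}_{14}$. So we can find $\beta\in H^{s+1}$, satisfying (\ref{bc}), such that $\pi_{14}\Delta\beta-*dF$ lies in a fixed finite-dimensional space of smooth forms. Here and below all choices are bounded and linear in $F$. The expression $\pi_{7}\Delta\beta$ involves only one derivative of $\beta$. Thus $\eta=d^{*}\beta$ satisfies
\begin{equation}\label{gauge}
\Delta\eta=d^{*}\pi_{7}\Delta\beta+\mbox{(smooth)},\qquad \eta\vert_{\partial X}=0,\qquad d^{*}\eta=0.
\end{equation}
These are the relative boundary conditions of Hodge theory, and the right hand side of the first equation is in $H^{s-1}$. So $\eta\in H^{s+1}$.

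Differentiating the identities $\beta\wedge\Theta(\phi)=0$ and $\beta\wedge\phi=\pm*\beta$ expresses $\pi_{1}d\beta$ and $\pi_{7}d\beta$ algebraically in terms of $\beta$ and $\eta$. By (\ref{dtheta}), $D\Theta_{\phi}(d\beta)+*d\beta$ lies in $H^{s+1}$. Also
$$*d(F+*d\beta)=*dF-\Delta\beta+d\eta\in H^{s}.$$
Hence $F-D\Theta_{\phi}(d\beta)$ and its exterior derivative both lie in $H^{s}$. By the Hodge decomposition it equals $-d\gamma_{1}$ modulo $H^{s+1}$, for some $\gamma_{1}\in H^{s+1}$.

By (\ref{bc}) we have $\beta\vert_{N}=i_{v}\rho$ for a vector field $v$ tangent to $N$. Extend the pointwise linear map $\beta\mapsto v$ to a smooth bundle map over $X$ and put $\alpha=\beta-i_{v}\phi$, which lies in ${\cal A}$. Since
$$D\Theta_{\phi}(d\,i_{v}\phi)={\cal L}_{v}\Theta(\phi)=d\,i_{v}\Theta(\phi)+i_{v}d\Theta(\phi),$$
the pair $\alpha$, $\gamma=\gamma_{1}-i_{v}\Theta(\phi)$ has the required property.

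\subsection{The non-linear problem}

\begin{prop}\label{genuine}
There are $\alpha\in{\cal A}$ and $\gamma\in H^{s+1}$ such that, on a neighbourhood of $K$, the form $\alpha$ is smooth, $\phi+d\alpha$ is positive and $\Theta(\phi+d\alpha)=\psi+d\gamma$.
\end{prop}

Let ${\cal F}$ be the Hilbert space of $H^{s}$ $4$-forms on $X$ satisfying (\ref{moment}). Write $B_{0}=B(\phi,\cdot)$ and let ${\cal F}_{0}\subset{\cal F}$ be its kernel. The formal adjoint of $B_{0}$ is essentially $v\mapsto{\cal L}_{v}\phi$. This has injective symbol, and a Killing field which vanishes on a hypersurface is zero, so the Dirichlet problem for $B_{0}B_{0}^{*}$ is uniquely soluble. Thus $B_{0}:H^{s}\rightarrow H^{s-1}$ has a right inverse which preserves smoothness. As ${\cal F}$ has finite codimension, we draw two conclusions: smooth forms are dense in ${\cal F}_{0}$, and $B_{0}$ is bounded below on the orthogonal complement of ${\cal F}_{0}$ in ${\cal F}$.

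For $(\alpha,\gamma,E)$ near $(0,0,E_{0})$ in ${\cal A}\times H^{s+1}\times{\cal E}$ define
$${\cal N}(\alpha,\gamma,E)=\Theta(\phi+d\alpha)-\psi-d\gamma-E+S_{\alpha}B(\phi+d\alpha,E).$$
This is a $C^{1}$ map, and it vanishes at $(0,0,E_{0})$ because $B_{0}E_{0}=0$. It takes values in ${\cal F}$. For $\phi+d\alpha$ restricts to $\rho$, so the first two terms restrict to forms of type $(2,2)$ on $N$; the third is exact and the last two vanish on $N$. By (\ref{bianchi}) and Lemma \ref{source},
\begin{equation}\label{nb}
B(\phi+d\alpha,{\cal N}(\alpha,\gamma,E))=0.
\end{equation}
For small $\alpha$ the operator $B(\phi+d\alpha,\cdot)$ is still injective on the orthogonal complement of ${\cal F}_{0}$. So to solve ${\cal N}=0$ it suffices to make the projection of ${\cal N}$ to ${\cal F}_{0}$ vanish.

The derivative of ${\cal N}$ at $(0,0,E_{0})$ is
$${\cal N}'(\alpha,\gamma,E)=L(\alpha,\gamma)-E+S_{0}\left(B_{0}E+B(d\alpha,E_{0})\right).$$
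It takes values in ${\cal F}_{0}$, by (\ref{nb}). The map $\alpha\mapsto S_{0}B(d\alpha,E_{0})$ is compact, by (\ref{bilinear}) and Rellich's lemma. So Lemma \ref{parametrix} shows that $F\mapsto{\cal N}'(QF,0)$ is a compact perturbation of the identity on ${\cal F}_{0}$. In particular the image of ${\cal N}'$ is closed and has finite codimension. Now let $F\in{\cal F}_{0}$ be smooth. Take $\alpha,\gamma$ from the second part of Proposition \ref{formal} and put $E=L(\alpha,\gamma)-F$, which lies in ${\cal E}$. By (\ref{linbianchi}) we have $B_{0}E+B(d\alpha,E_{0})=0$, so ${\cal N}'(\alpha,\gamma,E)=F$. Hence ${\cal N}'$ is onto.

By density we can choose a finite-dimensional space $Z$ of smooth triples, whose third entries vanish near $K$, such that $(F,z)\mapsto{\cal N}'((QF,0)+z)$ maps ${\cal F}_{0}\oplus Z$ onto ${\cal F}_{0}$. By the implicit function theorem, for every $E_{1}$ close to $E_{0}$ in ${\cal E}$ there is a small solution $(F,z)$ of
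$${\cal N}((QF,E_{1})+z)=0.$$
Take $E_{1}$ to vanish near $K$. Then so do the last two terms in the definition of ${\cal N}$, and we have $\Theta(\phi+d\alpha)=\psi+d\gamma$ on an open neighbourhood $U$ of $K$.

It remains to prove smoothness on $U$, up to and including $N$. By construction $\alpha$ differs from $\beta-i_{v}\phi$ by a smooth form, where $\beta$ satisfies (\ref{bc}) and $\eta=d^{*}\beta$ satisfies (\ref{gauge}). By the calculation in Lemma \ref{parametrix}, the equation $\pi_{14}*d\Theta(\phi+d\alpha)=0$ has the form
$$\pi_{14}\Delta\beta+T_{1}(d\alpha)\nabla^{2}\beta=T_{2}(\beta,\nabla\beta)+T_{3}\nabla\eta .$$
Here $T_{1},T_{2}$ are smooth fibrewise maps with $T_{1}(0)=0$, and $T_{3}$ is a smooth tensor. Since $d\alpha$ is uniformly small, the left hand side with the conditions (\ref{bc}) is still elliptic. If $\beta\in H^{k+1}_{\rm loc}(U)$ with $k\geq s$, then (\ref{gauge}) gives $\eta\in H^{k+1}_{\rm loc}(U)$. The coefficients and the right hand side above are then in $H^{k}_{\rm loc}(U)$, and so $\beta\in H^{k+2}_{\rm loc}(U)$. Thus $\beta$, and with it $\alpha$, is smooth on $U$.

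\subsection{Completion of the proof}

We claim that there is an embedding $j:M\rightarrow U$, isotopic to the inclusion in $M^{+}$ by an isotopy which is fixed near $N$. The pair $(M,N')$ is $1$-connected, so $M$ has a handle decomposition on $N'$ without handles of index $0$ or $1$ \cite{W}. Dually, it is built on $N$ with handles of index at most $5$, and it can be shrunk into any neighbourhood of the union of $N$ and the descending discs of these handles. Let $\Gamma\subset M$ be the subcomplex of the barycentric subdivision spanned by the barycentres of simplices not in $K$. It is a graph, and since $5+1<7$ a small isotopy makes the descending discs disjoint from it. Finally $K$ and $\Gamma$ are complementary skeleta, so any compact subset of $M\setminus\Gamma$ can be moved into $U$ by an isotopy fixed near $K$. This proves the claim.

The form $j^{*}(\phi+d\alpha)$ is a smooth torsion-free $G_{2}$-structure on $M$. It represents $\hrho$, and its Hodge dual is cohomologous to $\psi$. This completes the proof of Theorem \ref{main}.

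\section{Fillings and $G_{2}$-cobordisms}
\subsection{Prescribing all but a disc}

\begin{cor}\label{disc}
Let $W$ be a compact, simply connected, oriented $7$-manifold with boundary $N$. Let $\rho$ be a closed $SL(3,\bC)$-structure on $N$ which extends over $W$ as a closed form, and also as a positive form. Suppose that $\rho$ is strictly mean-convex or, more generally, that some closed $4$-form on $W$ restricts to a positive $(2,2)$-form on $N$. Then for any open disc $D\subset N$ there is a torsion-free $G_{2}$-structure on $W$ which restricts to $\rho$ on $N\setminus D$.
\end{cor}

To see this apply Theorem \ref{main} to the complement $M$ of an open ball in $W$. Pushing $D$ inwards along an arc, past the ball, gives an embedding of $W$ in $M$ which is the identity near $N\setminus D$. We pull back by this embedding.

The corollary shows that the rigidity statements of \cite{D1} need their hypotheses on the whole boundary.
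\begin{itemize}
\item Take $W=S^{6}\times[0,1]$ and give each end the structure of the boundary of a round ball in $\bR^{7}$. By Proposition 7 of \cite{D1} there is no solution with these boundary values. By Corollary \ref{disc} there is one as soon as a disc is left free.
\item Let $\rho_{0},\rho_{1}$ be Calabi-Yau structures on a simply connected $6$-manifold $Y$, with the same cohomology class and a common K\"ahler class. By Corollary 1 of \cite{D1}, a torsion-free cobordism between them can exist only if they are isomorphic. But there is always a torsion-free structure on $Y\times[0,1]$ with boundary value $\rho_{0}$ at one end, and $\rho_{1}$ outside a disc at the other.
\end{itemize}

\subsection{An example, and a question of Torelli type}

Donaldson asks in \cite[Section 4.2]{D1} whether these two rigidity statements persist when the cobordism is only assumed to be closed. Recall that $\rho$ is mean-convex, or mean-concave, if $d\trho$, or $-d\trho$, is non-negative and nowhere zero.

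\begin{prop}\label{example}
There is a compact simply connected $6$-manifold $N$ and a closed $G_{2}$-structure on $N\times\bR$ whose restrictions $\rho_{t}$ to the slices have the following properties.
\begin{enumerate}
\item The structures $\rho_{0}$ and $\rho_{1/\sqrt{2}}$ are integrable and not isomorphic.
\item On the four intervals into which $0,\pm1/\sqrt{2}$ divide the line, $\rho_{t}$ is alternately mean-convex and mean-concave.
\item No $\rho_{t}$ is the boundary value of a torsion-free $G_{2}$-structure on a collar.
\end{enumerate}
\end{prop}

We use torus bundles over a K3 surface, as in \cite{GP}. By the surjectivity of the period map and Yau's theorem there is a K3 surface with hyperk\"ahler forms $\kappa_{1},\kappa_{2},\kappa_{3}$ such that $[\kappa_{1}],[\kappa_{2}]$ are a basis for a primitive sublattice of its integral cohomology. Let $N$ be the principal $T^{2}$-bundle with connection forms $\theta_{1},\theta_{2}$ satisfying $d\theta_{i}=\kappa_{i}$. Primitivity implies that $N$ is simply connected. Put
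$$\eta_{1}=\kappa_{1}-t\kappa_{2}+\kappa_{3},\qquad \eta_{2}=t\kappa_{1}-\kappa_{2},\qquad \rho_{t}=\eta_{1}\wedge\theta_{1}+\eta_{2}\wedge\theta_{2}.$$
Then $d\rho_{t}=\kappa_{1}^{2}-\kappa_{2}^{2}=0$ on $N$, and $\partial_{t}\rho_{t}=d(\theta_{1}\wedge\theta_{2})$.

Regard the $\kappa_{i}$ as an orthonormal basis of $\bR^{3}$. The cross product of $\eta_{1},\eta_{2}$ is
$$\eta_{3}=\kappa_{1}+t\kappa_{2}+(t^{2}-1)\kappa_{3},$$
of length $v(t)=(t^{4}-t^{2}+2)^{1/2}$. For fixed $t$, after a linear change of $\theta_{1},\theta_{2}$ with determinant $1$, we have
$$\rho_{t}={\rm Re}\left((\eta'_{1}-i\eta'_{2})\wedge(\theta'_{1}+i\theta'_{2})\right),$$
where $\eta'_{1},\eta'_{2}$ are orthogonal and of length $v(t)^{1/2}$. So $\rho_{t}$ is an $SL(3,\bC)$-structure, and its total volume is a constant multiple of $v(t)$. For one choice of sign, $\omega_{t}=\theta_{1}\wedge\theta_{2}\pm\eta_{3}$ is a positive $(1,1)$-form for all $t$. Since $\partial_{t}\rho_{t}=d\omega_{t}$ on $N$, the form $\omega_{t}\wedge dt+\rho_{t}$ is a closed $G_{2}$-structure.

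The displayed formula for $\rho_{t}$ shows that $d\trho_{t}=f(t)\kappa_{1}^{2}$ for some function $f$, and $\kappa_{1}^{2}$ is a non-negative, nowhere zero $(2,2)$-form. By Hitchin's formula for the first variation, the derivative of the total volume is
$$\shalf\int_{N}\partial_{t}\rho_{t}\wedge\trho_{t}=-\shalf f(t)\int_{N}\theta_{1}\wedge\theta_{2}\wedge\kappa_{1}^{2}.$$
So $f$ is a non-zero constant multiple of $v'$, which has simple zeros at $0,\pm1/\sqrt{2}$ and no others. This gives the second assertion and the integrability in the first. The two integrable structures have different volumes, since $v(0)^{2}=2$ and $v(1/\sqrt{2})^{2}=7/4$.

Finally, $\kappa_{1}$ is exact on $N$ and its $(1,1)$ part is $v(t)^{-2}\eta_{3}$, which is semi-definite and nowhere zero. Its product with any positive $(2,2)$-form therefore has non-zero integral, so no such form is closed. The third assertion follows from (\ref{split}).

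\

{\bf Remarks}
\begin{itemize}
\item Proposition \ref{example} gives a negative answer to the first part of Question 1 in \cite{D1}, as it is posed there for integrable structures. Since $\rho_{0}$ is real-analytic, it also shows that analyticity alone does not guarantee a short torsion-free cobordism. The structures are not K\"ahler, so the example says nothing about K\"ahler ends or about the tamed homotopies in the second part of that question.
\item The hypothesis on $\pi_{1}(N')$ in Theorem \ref{main} was used only in 5.4, to avoid simplices of dimension $6$. We do not know whether it can be removed. Nor have we determined which strictly mean-convex forms can be prescribed on the entire boundary.
\end{itemize}

\end{document}
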